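\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bu}{\bar u}

\title{The bifurcation of the Ginzburg--Landau equation with multiplicative noise on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the bifurcation of the real Ginzburg--Landau equation on the whole line with multiplicative space-time white noise. All nonnegative solutions die out if the control parameter satisfies $\nu\le 1/24$. For $\nu>1/24$ a positive stationary solution attracts every nonzero one.

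Close to this point the dynamics is not described by an amplitude equation. We show that the rescaled logarithm of the solution converges to the KPZ fixed point kept below a wall. At distance $\delta$ from the threshold the stationary solution is typically of size $\exp(-\text{const}\cdot\delta^{-1/2})$. Its mean square lies between $c\delta^2/|\log\delta|$ and $C\delta^{1+\eta}$ for some $\eta>0$, so the linear growth law of the pitchfork fails by a power.
\end{abstract}

\section{Introduction}

We consider nonnegative solutions of the stochastic partial differential equation (SPDE)
\begin{equation}\label{spde}
du=\big[\tfrac12\partial_x^2u+\nu u-u^3\big]dt+u\,dW,\qquad x\in\R,
\end{equation}
where $\partial_tW$ is space-time white noise and the product is taken in the sense of It\^o. The noise preserves the solution $u=0$. Our aim is to find the value of $\nu$ at which this solution loses its stability, the state that bifurcates from it, and the law by which that state grows.

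On a bounded domain such questions are approached through amplitude equations \cite{Bl}. For general multiplicative noise, Fu and Bl\"omker \cite{FB} reduce an SPDE near a change of stability, on finite intervals of slow time, to a stochastic differential equation. For their example, the Ginzburg--Landau equation on an interval, the reduced equation is, up to constants,
\begin{equation}\label{sde}
d\gamma=[\nu\gamma-\gamma^3]dt+\sigma\gamma\,dB .
\end{equation}
It bifurcates at $\nu_c=\sigma^2/2$, and above this point the nontrivial stationary state has $\E\gamma^2=\nu-\nu_c$. The linear law is typical in finite dimensions \cite{Bax}. For SPDEs on bounded domains, extinction for strong noise and a nontrivial invariant measure for weak noise were proved in \cite{KKMS}. Persistence criteria in terms of Lyapunov exponents are given in \cite{FS}.

On large or unbounded domains the reduced model is again an SPDE; see \cite{BHP,BBS} for additive noise. Equation \eqref{spde} is the simplest such model with multiplicative noise, and its bifurcation has long been studied in physics \cite{BK,PK}. Grinstein, Mu\~noz and Tu \cite{GMT,TGM} and Mu\~noz and Hwa \cite{MH} observed that $\log u$ is a Kardar--Parisi--Zhang (KPZ) interface below a wall. They predicted a continuous transition with KPZ scaling and with moments growing like $(\nu-\nu_c)^\beta$ for an anomalous exponent $\beta$. Simulations give values of $\beta$ between $1.5$ and $1.8$ \cite{TGM,Kis}. To our knowledge these predictions have not been proved.

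Our contribution is a rigorous theory of this bifurcation. We show that $\nu_c=1/24$, that the transition is continuous, and that the bifurcating state is unique and globally attracting. We identify the effective dynamics near $\nu_c$. Finally, we bound the mean square between two powers, which gives $1<\beta\le2$ for any such exponent. We do not prove that $\beta$ exists, and we do not determine its value.

The picture of an interface below a wall is taken from the physics papers above. The principle that a polymer free energy decides survival also appears for branching random walks in random environment \cite{CY}. We use known results on the linear equation as input. The main new step is the strict inequality $\beta>1$. It rests on a balance identity with a Brownian test function, and on the fact that the solution has deep holes at a positive fraction of all length scales.

Section 2 contains the setting and the results that we quote. The main results are stated in Section 3 and proved in Section 4. In Section 5 we compare the line with the interval.

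\section{Setting and known results}

Let $W$ be a two-sided cylindrical Wiener process on $L^2(\R)$ with filtration $(\mathcal F_t)$, and let $p_t$ be the heat kernel. Throughout,
\[
\nu=\tfrac1{24}+\delta .
\]
Constants $c,C>0$ may change from line to line. Unless we say otherwise, they are uniform in $\delta\le1$.

Let $Z(s,y;t,x)$, $s<t$, be the Green's function of $dz=[\frac12\partial_x^2z+\frac1{24}z]dt+z\,dW$, and put
\[
Z_{s,t}f(x)=\int Z(s,y;t,x)f(y)\,dy,\qquad Z^\delta_{s,t}=e^{\delta(t-s)}Z_{s,t}.
\]
We use the following results.

\begin{description}
\item[(Z1)] \cite{AKQ,AJRS} Almost surely $Z$ is continuous and strictly positive, and $Z_{r,t}Z_{s,r}=Z_{s,t}$. The kernel of $Z_{s,t}$ depends only on the noise in $[s,t]$ and has mean $e^{(t-s)/24}p_{t-s}(x-y)$. The law of $Z$ is invariant under translations and under time reversal. For fixed $s,t$ the law of $Z/p_{t-s}(x-y)$ is invariant under separate shifts of $x$ and $y$. Omitting the times,
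\begin{equation}\label{quad}
Z(y,x)Z(y',x')\ge Z(y,x')Z(y',x)\qquad\text{for } y\le y',\ x\le x'.
\end{equation}
There are finite measures $\bQ_{s;t,x}$ on continuous paths $X:[s,t]\to\R$ with $X_t=x$, whose finite-dimensional densities are the products $\prod_kZ(t_{k-1},x_{k-1};t_k,x_k)$ with $t_0=s$.

\item[(Z2)] \cite[Section 3]{AJRS} For some $k_0$ there are random variables $\Upsilon_s$ with all moments, depending only on the noise in $[s,s+2]$, such that
\[
Z(r,y;t,x)\le\Upsilon_s\,(1+|x|+|y|)^{k_0}\,p_{t-r}(x-y)\qquad\text{for } s\le r<t\le s+2 .
\]

\item[(Z3)] \cite[Propositions 4.1 and 4.2]{CGH} For $t\ge1$ and $a\ge0$,
\[
\PP\Big(\sup_{|x|\le t^{2/3}}|\log Z(0,0;t,x)|\ge at^{1/3}\Big)\le Ce^{-ca^{3/2}} .
\]
The constant $1/24$ is the one found in \cite{ACQ}.

\item[(Z4)] \cite{BG,FQ} If $B$ is a two-sided standard Brownian motion independent of $W$, then $\log Z_{s,t}e^B(\cdot)-\log Z_{s,t}e^B(0)$ is again such a Brownian motion.

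\item[(Z5)] \cite{Wu}, see also \cite{QS,Vi}. As $\eps\to0$, the field
\[
\cL_\eps(s,y;t,x)=\eps\log Z(\eps^{-3}s,\eps^{-2}y;\eps^{-3}t,\eps^{-2}x)
\]
converges in law, locally uniformly, to a field $\cL$. Up to constant rescalings, $\cL$ is the directed landscape of \cite{DOV}. The process $\mathcal A(x)=\sup_y\cL(0,y;1,x)$ is a rescaled Airy$_1$ process \cite{MQR}; it is continuous, stationary and ergodic \cite{Pu}. Both $\cL(0,0;1,0)$ and $\mathcal A(0)$ have rescaled Tracy--Widom laws, whose support is $\R$.
\end{description}

Let $\mathcal P$ be the set of nonnegative measurable functions of polynomial growth. By (Z1) and (Z2), $Z_{s,t}$ preserves $\mathcal P$, locally uniformly in time.

\begin{definition}
A solution of \eqref{spde} with $u(s)=f\in\mathcal P$ is a measurable function $u\ge0$ with
\begin{equation}\label{duh}
u(t)=Z^\delta_{s,t}f-\int_s^tZ^\delta_{r,t}\,u(r)^3\,dr\qquad\text{for all } t>s .
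\end{equation}
\end{definition}

For adapted processes with bounded moments, the stochastic Fubini theorem shows that \eqref{duh} is equivalent to the usual mild formulation. We prefer \eqref{duh} because it can be solved pathwise.

\begin{lemma}\label{wp}
For every $f\in\mathcal P$ there is a unique solution, and
\begin{equation}\label{fk}
u(t,x)=e^{\delta(t-s)}\int f(X_s)\exp\Big(-\int_s^tu(r,X_r)^2dr\Big)\,d\bQ_{s;t,x}.
\end{equation}
It is continuous in $x$, and strictly positive unless $f=0$ almost everywhere. If $v$ is the solution with datum $g\le f$, then $0\le u-v\le Z^\delta_{s,t}(f-g)$. Moreover, for almost every $r\in(s,t)$,
\begin{equation}\label{bal}
\frac{d}{dr}Z_{r,t}u(r)=\delta Z_{r,t}u(r)-Z_{r,t}u(r)^3,
\end{equation}
and for $0\le g\le f$,
\begin{equation}\label{small}
\int_s^t\|Z^\delta_{s,r}g\|_\infty^2\,dr\le\tfrac12\quad\Longrightarrow\quad u(t)\ge\tfrac12Z^\delta_{s,t}g .
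\end{equation}
\end{lemma}

\begin{proof}
For a potential $V\ge0$ of polynomial growth, define $Z^V_{s,t}f$ by the right hand side of \eqref{fk} with $V$ in place of $u^2$. Differentiating the exponential in its upper or lower limit gives
\[
Z^V_{s,t}=Z^\delta_{s,t}-\int_s^tZ^\delta_{r,t}V(r)Z^V_{s,r}\,dr=Z^\delta_{s,t}-\int_s^tZ^V_{r,t}V(r)Z^\delta_{s,r}\,dr .
\]
By the first identity, $w(t)=Z^V_{s,t}f+\int_s^tZ^V_{r,t}F(r)dr$ solves
\[
w(t)=Z^\delta_{s,t}f+\int_s^tZ^\delta_{r,t}(F-Vw)(r)\,dr .
\]
By the second identity and Fubini's theorem, it is the only solution of polynomial growth. The choice $V=u^2$ gives \eqref{fk} and positivity. The choice $V=u^2+uv+v^2$ gives comparison and uniqueness.

For existence, replace $u^3$ by $u\min(u^2,n)$. Picard iteration converges, as the $k$-th increment is at most $(3n(t-s))^kZ^\delta_{s,t}f/k!$. By the linear formula the resulting solutions lie between $0$ and $Z^\delta_{s,t}f$ and decrease in $n$. Dominated convergence gives \eqref{duh} for their limit, and also continuity in $x$.

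Equation \eqref{bal} follows by applying $Z_{r,t}$ to \eqref{duh} at time $r$. For \eqref{small}, insert $v(r)^3\le\|Z^\delta_{s,r}g\|_\infty^2Z^\delta_{s,r}g$ into \eqref{duh} for $v$.
\end{proof}

\begin{lemma}\label{max}
The solutions with constant data $u(0)=n$ increase to a solution $\bu$ on $(0,\infty)$, which dominates every solution started at time $0$. It is adapted and stationary in space. With $U_t=1+\sup_x\bu(t,x)/(1+|x|)$ we have
\begin{equation}\label{mom}
\E\sup_{x\in[0,1]}\bu(t,x)^q+\E\,U_t^q\le C_q\qquad\text{for all } t\ge1,\ q\ge1 .
\end{equation}
There is an adapted solution $u^*$ on $\R\times\R$, stationary in time and space, such that $\bu(t)$ decreases in law to $u^*(0)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $m(r)=Z^\delta_{r,t}u(r)(x)$. By \eqref{bal} and Jensen's inequality, $m'\le-m^3/(Z^\delta_{r,t}1(x))^2$. Hence
\[
u(t,x)^{-2}\ge2\int_{(t-1)\vee0}^t\big(Z^\delta_{r,t}1(x)\big)^{-2}dr .
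\]
With (Z2) this bounds $u(t,x)$ by $C\Upsilon_{t-1}(1+|x|)^{k_0}(t\wedge1)^{-1/2}$, whatever the initial datum. So the limit $\bu$ is finite, and it solves \eqref{duh} from every positive time. Translation invariance gives \eqref{mom}. The comparison estimate for the data $f$ and $f\wedge n$ shows that $\bu$ is maximal. The maximal solution started at time $s$ therefore decreases as $s\to-\infty$, and we let $u^*$ be its limit.
\end{proof}

\section{Formal derivation and the main results}

Formally, $h=\log u$ solves the KPZ equation with an extra drift $\delta-e^{2h}$. Without this drift, $h$ has asymptotic velocity zero. Over a time $t$ it fluctuates by $t^{1/3}$, on the length scale $t^{2/3}$. The term $\delta t$ competes with these fluctuations when $t\approx|\delta|^{-3/2}$. This suggests the ansatz
\begin{equation}\label{ansatz}
\delta=\mu\eps^2,\qquad u(t,x)=\exp\big(\eps^{-1}h_\eps(\eps^3t,\eps^2x)\big).
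\end{equation}
In these variables the nonlinearity vanishes in the limit where $h_\eps<0$, and it forbids positive values.

We thus expect the KPZ fixed point with drift $\mu$, cut off at a wall at height $0$. To define it, let $h_0\le0$ be bounded and continuous, fix $t>0$, and let $t_k=kt/n$. Put $h^n_0=h_0$ and
\begin{equation}\label{scheme}
h^n_k(x)=\min\Big\{0,\ \frac{\mu t}n+\sup_y\big[h^n_{k-1}(y)+\cL(t_{k-1},y;t_k,x)\big]\Big\},\qquad k=1,\dots,n .
\end{equation}

Our first result locates the bifurcation.

\begin{theorem}\label{T1}
Let $u$ be a solution with $\mathcal F_0$-measurable initial datum in $\mathcal P$.
\begin{enumerate}
\item[(i)] If $\nu\le1/24$, then $\sup_x\E u(t,x)^2\to0$ as $t\to\infty$. For $-1\le\delta<0$ and $t\ge2$ this supremum is at most $C\exp(-c|\delta|^{3/2}t)$.
\item[(ii)] If $\nu>1/24$, then $u^*$ is strictly positive. If $u(0)$ is almost surely nonzero, then for every $x$
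\[
u(t,x)/u^*(t,x)\to1\qquad\text{in probability as } t\to\infty .
\]
\end{enumerate}
In particular, the invariant probability measures on $\mathcal P$ are the Dirac mass at $0$ in case (i), and its convex combinations with the law of $u^*(0)$ in case (ii).
\end{theorem}

The second result describes the critical behaviour. For $\delta\ge0$ we write
\[
T_\delta=\max\{1,\delta^{-3/2}\},\qquad T_0=\infty .
\]

\begin{theorem}\label{T2}
There is $\eta>0$ such that the following holds for all $\delta\ge0$ and $t>0$ for which $T=\min\{t,T_\delta\}$ is sufficiently large.
\begin{enumerate}
\item[(a)] We have $\displaystyle \frac{c\,T^{-4/3}}{\log T}\le\E\,\bu(t,x)^2\le C\,T^{-2/3-\eta}$.
\item[(b)] For every $\epsilon>0$ there is $a>1$ such that, for $T$ large depending on $\epsilon$,
\[
\PP\big(a^{-1}T^{1/3}\le-\log\bu(t,x)\le aT^{1/3}\big)\ge1-\epsilon .
\]
\end{enumerate}
In particular, as $\delta=\nu-1/24\downarrow0$,
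\begin{equation}\label{beta}
\frac{c\,\delta^2}{|\log\delta|}\le\E\,u^*(t,x)^2\le C\,\delta^{1+\eta},
\end{equation}
and the laws of $-\delta^{1/2}\log u^*(t,x)$ are tight in $(0,\infty)$.
\end{theorem}

The third result takes the place of the approximation by an amplitude equation.

\begin{theorem}\label{T3}
Let $\mu\in\R$ and $t>0$. As $n\to\infty$, $h^n_n$ converges locally uniformly in probability to a continuous function $h(t,\cdot)$. If $u$ is the solution of the form \eqref{ansatz} with $h_\eps(0,\cdot)=h_0$, then
\[
h_\eps(t,\cdot)\to h(t,\cdot)\qquad\text{as } \eps\to0,
\]
in law for the locally uniform topology, jointly for finitely many times.
\end{theorem}

\begin{remark}
On the correlation length $\delta^{-1}$ a Brownian profile has $O(1)$ near-maximal points. If each of them touched the wall, the mean square would be of order $\delta$, as for \eqref{sde}. The upper bound in \eqref{beta} says that most of them do not.
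\end{remark}

\section{Estimates and proofs}

\subsection{The linear equation}

For $\tau=t-s\ge1$ and $z\in\R$, let $\Theta=\Theta_{s,t}(z)\ge0$ be the smallest number such that, for all $x,y$,
\begin{equation}\label{glob}
\Big|\log Z(s,y;t,x)+\frac{(x-y)^2}{2\tau}\Big|\le\tau^{1/3}\Big(\Theta+\log\Big(1+\frac{|x-z|+|y-z|}{\tau^{2/3}}\Big)\Big).
\end{equation}

\begin{lemma}\label{theta}
We have $\PP(\Theta\ge a)\le Ce^{-ca^{3/2}}$, uniformly in $\tau\ge1$ and $z$.
\end{lemma}

\begin{proof}
Let $z=0$ and $\ell=\tau^{2/3}$. For $x,y\in[0,\ell]$, \eqref{quad} gives
\[
\frac{Z(0,x)Z(y,0)}{Z(0,0)}\le Z(y,x)\le\frac{Z(0,x)Z(y,\ell)}{Z(0,\ell)} .
\]
By (Z3), translation invariance and time reversal, the supremum over $[0,\ell]^2$ of the left hand side of \eqref{glob}, divided by $\tau^{1/3}$, has the stated tail. By (Z1) it has the same law on every square $(i\ell,j\ell)+[0,\ell]^2$. A union bound over $(i,j)\in\mathbb Z^2$ finishes the proof, since $\sum_{i,j}\exp(-c\log^{3/2}(1+|i|+|j|))<\infty$.
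\end{proof}

Powers of $\tau$ are bounded by $e^{C\tau^{1/3}}$. So for $z=0$ and $|x|,|y|\le\tau^{2/3}$, \eqref{glob} yields
\begin{equation}\label{cons}
\begin{gathered}
Z(s,y;t,x)\ge e^{-\tau^{1/3}(\Theta+C)},\\
\int(1+|y'|)Z(s,y';t,x)\,dy'+\int Z(s,y;t,x')\,dx'\le e^{\tau^{1/3}(\Theta+C)} .
\end{gathered}
\end{equation}

We also need Laplace's method. Suppose that $(g_\eps,\cL_\eps)\to(g,\cL)$ in law, locally uniformly, where $g$ is continuous and $g_\eps(y)\le C(1+|y|)$. By \eqref{glob} and the tightness of $\Theta$, large $|y|$ do not contribute, and
\begin{equation}\label{lap}
\eps\log\int e^{[g_\eps(y)+\cL_\eps(s,y;t,x)]/\eps}\,\eps^{-2}dy\ \longrightarrow\ \sup_y\big[g(y)+\cL(s,y;t,x)\big]
\end{equation}
locally uniformly in $x$, jointly with $(g_\eps,\cL_\eps)$. The same holds with $y$ restricted to a compact interval.

\begin{lemma}\label{ott}
Let $\tau\ge1$, let $I$ be an interval of length at most $\tau^{2/3}$, and let $N_I^2=\int_0^\tau\|Z_{0,s}1_I\|_\infty^2\,ds$. Then $\PP(N_I\ge e^{a\tau^{1/3}})\le Ce^{-ca}$.
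\end{lemma}

\begin{proof}
We adapt Ottaviani's maximal inequality. Let $M_s=\int Z_{0,s}1_I\,dx$. For an integer $k\le\tau$, Jensen's inequality gives
\[
\log M_{2\tau}\ge\log M_k+M_k^{-1}\int Z_{0,k}1_I(y)\log G(y)\,dy,\qquad G(y)=\int Z(k,y;2\tau,x)\,dx .
\]
Here $G$ is independent of $\mathcal F_k$, and $\E|\log G(y)|\le C\tau^{1/3}$ by \eqref{cons}. Given $\mathcal F_k$, we thus have $\log M_{2\tau}\ge\log M_k-2C\tau^{1/3}$ with probability at least $1/2$. Stopping at the first $k$ with $M_k\ge e^{a\tau^{1/3}}$ and using \eqref{cons}, we obtain
\[
\PP\Big(\max_{k\le\tau}M_k\ge e^{a\tau^{1/3}}\Big)\le2\,\PP\big(\log M_{2\tau}\ge(a-2C)\tau^{1/3}\big)\le Ce^{-ca}.
\]
By (Z2) and Minkowski's inequality, $\E[\|Z_{0,s}1_I\|_\infty^2\,|\,\mathcal F_k]\le CM_k^2$ for $s\in[k+1,k+2]$, and $\E\|Z_{0,s}1_I\|_\infty^2\le C\tau^2$ for $s\le1$. The expectation of $N_I^2$ on the event $\{\max_kM_k<e^{a\tau^{1/3}}\}$ is therefore at most $C\tau^2e^{2a\tau^{1/3}}$. Markov's inequality gives $\PP(N_I\ge e^{2a\tau^{1/3}})\le Ce^{-ca}$.
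\end{proof}

\subsection{Survival and attraction}

For $j\in\mathbb Z$ let $H(t,j)=\min_{[j,j+1]}\log u(t,\cdot)$, and let $\bar H$ be the same quantity for $\bu$.

\begin{lemma}\label{surv}
Let $\delta\ge0$ and $\tau\ge1$. There are random variables $D(j)\ge0$, depending only on the noise in $[s,s+\tau]$, with $\E e^{c_0D(j)}\le C_0$ for universal constants $c_0,C_0$, such that every solution satisfies
\begin{equation}\label{lind}
H(s+\tau,j)\ge\min\{H(s,j)+\delta\tau,\,0\}-\tau^{1/3}D(j).
\end{equation}
Consequently, for $t\ge1$ and $T=\min\{t,T_\delta\}$,
\begin{equation}\label{low}
\PP\big(\bar H(t,j)\le-aT^{1/3}\big)\le Ce^{-ca}.
\end{equation}
If $\delta>0$ and $u(0)$ is almost surely nonzero, then for every $j$
\begin{equation}\label{low2}
\limsup_{t\to\infty}\PP\big(H(t,j)\le-aT_\delta^{1/3}\big)\le Ce^{-ca}.
\end{equation}
\end{lemma}

\begin{proof}
Let $I=[j,j+1]$, and define $N_I$ with the noise in $[s,s+\tau]$. We apply \eqref{small} to
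\[
g=\min\big\{e^{H(s,j)},\,e^{-\delta\tau}/(2N_I)\big\}\,1_I .
\]
By \eqref{cons} we obtain \eqref{lind} with $D(j)=\Theta_{s,s+\tau}(j)+\tau^{-1/3}\log^+N_I+C$. Lemmas \ref{theta} and \ref{ott} give the exponential moment.

Choose $A\ge1$ with $C_0\exp(-c_0A^{2/3})\le1/2$, and let $\tau\in[AT_\delta,2AT_\delta]$. Along times $s_k=s_0+k\tau$, the quantities $y_k=\E[\exp(-c_0\tau^{-1/3}H(s_k,j))\,|\,\mathcal F_{s_0}]$ satisfy $y_k\le C_0+\frac12y_{k-1}$ by \eqref{lind}. Hence $y_k\le2C_0+2^{-k}y_0$.

For \eqref{low2} take $s_0=1$, where $y_0<\infty$ almost surely, and choose $\tau$ so that $t$ is one of the $s_k$. For \eqref{low} take $s_0=0$, where $y_0=0$. If $t<AT_\delta$, use instead a single step of length $t$.
\end{proof}

\begin{lemma}\label{sync}
Let $\delta>0$ and let $u(0)$ be almost surely nonzero. Then $\phi=u/\bu$ satisfies $\E\phi(t,x)\to1$ as $t\to\infty$, for every $x$.
\end{lemma}

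\begin{proof}
Here constants may depend on $\delta$, and we may take $x=0$. By \eqref{fk},
\[
d\pi=\frac{e^{\delta(t-1)}}{\bu(t,0)}\;\bu(1,X_1)\exp\Big(-\int_1^t\bu(r,X_r)^2dr\Big)d\bQ_{1;t,0}
\]
is a probability measure. Integrating out the path before time $s$ and using \eqref{fk} for $u$ and $\bu$, we find
\[
\int\phi(s,X_s)\,d\pi=\frac{e^{\delta(t-1)}}{\bu(t,0)}\int u(1,X_1)\exp\Big(-\int_1^su^2\,dr-\int_s^t\bu^2\,dr\Big)d\bQ_{1;t,0}.
\]
The derivative in $s$ equals $\int(\bu^2-u^2)\phi\,d\pi$, which is at least $\int u^2(1-\phi)\,d\pi$. So the left hand side increases to $\phi(t,0)\le1$, and for all $\kappa>0$ and $0<S\le t-1$,
\begin{equation}\label{avg}
1-\phi(t,0)\le\frac1{\kappa^2S}+\frac1S\int_{t-S}^t\pi\big(u(s,X_s)<\kappa\big)\,ds .
\end{equation}

Fix $\epsilon>0$. We take $\kappa=e^{-\delta\tau}$ and $S=n\tau$, with $\tau$ large and then $n$ large. For $\theta\in(0,\tau]$ put $s_k=t-\theta-(n-k)\tau$ for $0\le k\le n$, and $s_{n+1}=t$.

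Call a path \emph{slow} if $\sum_{k=0}^n|X_{s_{k+1}}-X_{s_k}|\le vn\tau$. Dropping the factor $\exp(-\int\bu^2)$ after time $s_0$ and using (Z1) and \eqref{mom},
\[
\E\big[\bu(t,0)\,\pi(\text{not slow})\big]\le Ce^{\nu(n+1)\tau}e^{-vn\tau}(2e^{\tau/2})^{n+1}\le Ce^{-n}
\]
for a suitable $v=v(\nu)$. By \eqref{low}, $\E\pi(\text{not slow})\to0$ as $n\to\infty$, uniformly in $\theta$ and large $t$. Slow paths produce at most $(C\tau)^{n+1}$ sequences $j_k=\lfloor X_{s_k}\rfloor$, and $|j_k|\le Cn\tau$.

Let $D_i(j)$ be the variables of Lemma \ref{surv} for $[s_{i-1},s_i]$. Call $(k,j)$ \emph{bad} if
\[
\sum_{i=k-m+1}^kD_i(j)>\tfrac12m\,\delta\tau^{2/3}\qquad\text{for some } 1\le m\le k .
\]
Iterating \eqref{lind} shows that $H(s_k,j)\ge-\delta\tau$ whenever $(k,j)$ is not bad and $H(s_0,j)\ge-k\delta\tau/2$. By \eqref{low2} and a union bound, the last condition holds for all $k\ge\epsilon n$ and $|j|\le Cn\tau$, with a probability tending to $1$ as $t\to\infty$ and then $n\to\infty$.

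Suppose that $(k,j_k)$ is bad for at least $\epsilon n$ indices $k\in\{1,\dots,n\}$. Starting with the last bad index and moving backwards, we cover all of them by disjoint intervals $\{k-m+1,\dots,k\}$ as in the definition. There are at most $3^n$ systems of intervals, and variables $D_i$ with different $i$ are independent. The probability that this happens for some slow sequence is therefore at most
\[
(C\tau)^{n+1}\,3^n\,C_0^n\exp\big(-\tfrac12c_0\,\epsilon n\,\delta\tau^{2/3}\big).
\]
For large $\tau$ this tends to $0$ as $n\to\infty$.

Outside these exceptional events, every slow path has $u(s_k,X_{s_k})<\kappa$ for at most $2\epsilon n$ of the indices $k\in\{1,\dots,n\}$. Integrating over $\theta$ in \eqref{avg}, and letting $t\to\infty$ and then $n\to\infty$, we get $\limsup_t\E[1-\phi(t,0)]\le2\epsilon$.
\end{proof}

\subsection{Holes}

In this subsection $T$ is large, $0\le\delta\le T^{-2/3}$, and $s\in[T/2,T]$ is fixed. Given a large constant $\Lambda$ and $\tau_0\ge T^{1/4}$, put
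\[
\tau_i=\Lambda^{3i}\tau_0,\qquad\ell_i=\tau_i^{2/3},\qquad d_i=\tau_i^{1/3},\qquad s_0=s,\qquad s_{i+1}=s_i-\tau_i,
\]
for $0\le i\le n$, where $\tau_n\le T/8$. We call $[s_{i+1},s_i]$ \emph{slab} $i$. Slab $n$ comes first in time and slab $0$ last. Note that $\delta\tau_i\le d_i$ and $d_i\ge T^{1/12}$. By \eqref{mom}, the event
\[
\mathcal C=\{U_{s_i}\le T\text{ for }0\le i\le n+1\}
\]
has probability at least $1-CT^{-4}$.

By (Z5) there is $b\in(0,1)$ such that $2p_*:=\PP(\max_{[-2b,2b]}\mathcal A<-3)>0$. We say that slab $i$ \emph{digs a hole at} $x$ if
\[
Z^\delta_{s_{i+1},s_i}\big[T(1+|\cdot|)\big]\le e^{-2d_i}\quad\text{on }[x-2b\ell_i,\,x+2b\ell_i].
\]
This depends only on the noise in slab $i$. We apply \eqref{lap} with $\eps=1/d_i$ and $g=0$. For large $T$ we obtain two facts, the second from the ergodicity of $\mathcal A$.
\begin{enumerate}
\item[(H1)] Each slab digs a hole at $0$ with probability at least $p_*$.
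\item[(H2)] For every $\epsilon>0$ there is $K\ge1$ such that slab $i$ digs a hole at some point of $[K\ell_i,2K\ell_i]$ with probability at least $1-\epsilon$.
\end{enumerate}
For $j<i$ we say that slab $j$ \emph{spoils} this hole if $\Theta_{s_{j+1},s_j}(x)>\Lambda^{(i-j)/2}$. By Lemma \ref{theta} this has probability at most $C\exp(-\Lambda^{(i-j)/2})$, given the noise before slab $j$.

\begin{lemma}\label{keep}
Let $\Lambda$ be large enough and then $T$ large enough. On $\mathcal C$, if slab $i$ digs a hole at $x$ with $|x|\le T$ and no slab spoils it, then $\bu(s,\cdot)\le e^{-d_i}$ on $[x-b\ell_i,x+b\ell_i]$.
\end{lemma}

\begin{proof}
We show by induction on $k=i-j$ that
\[
\bu(s_j,x')\le e^{-(1+2^{-k})d_i}\qquad\text{for }|x'-x|\le(1+2^{-k})b\ell_i .
\]
For $k=0$ this follows from $\bu(s_i)\le Z^\delta_{s_{i+1},s_i}\bu(s_{i+1})$.

Let $k\ge1$, take $x'$ as above, and put $r=|y-x'|/\ell_j$. The logarithm on the right of \eqref{glob}, with $z=x$, is at most $\log(5\Lambda^{2k}(1+r))$. So for large $\Lambda$,
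\[
e^{\delta\tau_j}Z(s_{j+1},y;s_j,x')\le\exp\big(d_j[2\Lambda^{k/2}-r^2/4]\big).
\]
We integrate this against $\bu(s_{j+1},y)$, splitting at $r_0=b(\Lambda^2/2)^k$.

For $r\le r_0$ the induction hypothesis applies at $y$. Since $2^{-k}d_i=(\Lambda/2)^kd_j$, this region contributes at most
\[
C\ell_j\exp\big(d_j[2\Lambda^{k/2}-(\Lambda/2)^k]\big)\,e^{-(1+2^{-k})d_i}.
\]
For $r>r_0$ we use $\bu(s_{j+1},y)\le T(1+|y|)$ and $r_0^2/8\ge5\Lambda^k$. This region contributes at most $CT^3e^{-3d_i}$. As $d_j\ge T^{1/12}$, each contribution is at most half of the required bound.
\end{proof}

The next lemma needs a failure probability far below the probability that $\bu$ is of order one at a given point. This is why the position of each hole is left free.

\begin{lemma}\label{holes}
Let $\tau_0=T^{1/4}$ and let $n$ be maximal with $\tau_n\le T^{1/2}$. There are constants $\Lambda\ge3$ and $K\ge1$ such that the following holds with probability at least $1-CT^{-4}$. For at least $\log T/(24\log\Lambda)$ indices $i$ there is $x_i\in[K\ell_i,2K\ell_i]$ with
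\[
\bu(s,\cdot)\le e^{-\sqrt{\ell_i}}\quad\text{on }[x_i,\,x_i+b\ell_i].
\]
\end{lemma}

\begin{proof}
Let $x_i$ be the smallest point of $[K\ell_i,2K\ell_i]$ at which slab $i$ digs a hole. Put $\chi_i=1$ if there is no such point and $\chi_i=0$ otherwise. Let $\sigma_j$ be the number of $i>j$ whose hole at $x_i$ is spoiled by slab $j$.

Given the noise before slab $j$, the event $\sigma_j\ge k$ has probability at most $C\exp(-\Lambda^{k/2})$ for $k\ge1$, whatever $K$ is. We fix $\Lambda$ so large that the conditional expectation of $\Lambda^{200\sigma_j}$ is at most $2$. Then we fix $K$ by (H2) with $\epsilon=\Lambda^{-200}$. By the Cauchy--Schwarz inequality, the conditional expectation of $\Lambda^{100(\chi_j+\sigma_j)}$ is at most $2$. Conditioning successively and using $\Lambda^{n+1}\ge T^{1/12}$,
\[
\PP\Big(\sum_{j=0}^n(\chi_j+\sigma_j)\ge\frac{n+1}2\Big)\le(2\Lambda^{-50})^{n+1}\le\Lambda^{-48(n+1)}\le T^{-4}.
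\]
Otherwise at least $(n+1)/2$ holes are dug and not spoiled, and Lemma \ref{keep} applies on $\mathcal C$.
\end{proof}

A Brownian motion stays below a flat barrier on $[0,L]$ with probability of order $L^{-1/2}$. We show that each hole improves this by a fixed factor.

\begin{lemma}\label{bm}
Given $K\ge1$ and $b\in(0,1)$, there is $\gamma\in(0,1)$ with the following property. Let $L\ge3$, $\lambda=\log L$ and $m\ge0$. Suppose that $2\lambda^2\le l_1$, that $l_{i+1}\ge6l_i$, that $3Kl_m\le L$, and that $x_i\in[Kl_i,2Kl_i]$. Put $\varphi=\sum_{i=1}^m\sqrt{l_i}\,1_{[x_i,x_i+bl_i]}$. Then a standard Brownian motion $B$ satisfies
\[
\PP\Big(\int_0^Le^{B(y)-\varphi(y)}dy\le4\lambda^2\Big)\ge c\,(1+\gamma)^mL^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $\xi=-B-\lambda$. A path is \emph{alive} at $y_0=\lambda^2$ if $B\le1$ on $[0,y_0]$ and $\xi(y_0)\in[\lambda,2\lambda]$. By the reflection principle this has probability at least $c/\lambda$. After $y_0$ a path is killed when $\xi$ hits $0$, with one exception. A path that hits $0$ in a window $[x_i,x_i+bl_i]$ is \emph{rescued} if it stays above $-\sqrt{l_i}$ in the window and ends it in $(0,\sqrt{l_i}]$. For a path that is alive at $L$ we have $B-\varphi\le-\lambda$ on $[y_0,L]$, so the integral is at most $e\lambda^2+1\le4\lambda^2$.

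Outside the interiors of the windows let $V_q(y)=\E[\xi(y)^q;\text{ alive at }y]$. Then $V_1(y_0)\ge c$ and $V_3(y_0)\le4y_0V_1(y_0)$. Without rescues, $V_1$ is constant and $V_3'=3V_1$. If the rescued paths of window $i$ add $\Delta_i$ to $V_1$, they add at most $l_i\Delta_i\le x_i\Delta_i$ to $V_3$. Hence $V_3(y)\le4yV_1(y)$ throughout.

The point $x_i/2$ lies after $y_0$ and after the previous window. By the last inequality, the paths with $\xi(x_i/2)\le2\sqrt{x_i}$ carry at least half of $V_1(x_i/2)$. From such a value $\xi$, the reflection principle shows that the path is alive and in $J=[\frac12\sqrt{l_i},\sqrt{l_i}]$ at $x_i$ with probability at least $c(K)\,\xi/\sqrt{l_i}$. From $J$ it is rescued and ends the window in $J$ with probability at least $c(b)$, by scaling. Thus $\Delta_i\ge\gamma V_1(x_i/2)$, and $V_1(L)\ge c(1+\gamma)^m$. By H\"older's inequality,
\[
\PP(\text{alive at }L)\ge V_1(L)^{3/2}V_3(L)^{-1/2}\ge V_1(L)/(2\sqrt L).\qedhere
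\]
\end{proof}

\subsection{Bounds on the mean square}

From now on $\lambda=\log T$ and $R=T^{2/3}\lambda$. Recall that the moments of $\bu(t,x)$ do not depend on $x$ and do not increase in $t$.

\begin{lemma}\label{upper}
There is $\eta>0$ such that $\E\bu(T+1,0)^2\le CT^{-2/3-\eta}$ for large $T$ and $0\le\delta\le T^{-2/3}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the balance identity.} Let $B$ be a two-sided Brownian motion independent of $W$. For $s\in[T/2,T]$ put
\[
Y_s(y)=\int Z(s,y;2T,x)e^{B(x)}dx ,
\]
and let $\tilde Y_s(y)$ be the same integral over $|x|\le2R$. With $M_s=\int\bu(s)\tilde Y_s\,dy$, equation \eqref{bal} gives
\[
\int_{T/2}^TP_s\,ds=\frac{\delta T}2+\log M_{T/2}-\log M_T,\qquad P_s=M_s^{-1}\int\bu(s)^3\,\tilde Y_s\,dy .
\]
By \eqref{glob}, \eqref{mom} and $\E\max_{|x|\le2R}B\le C\sqrt R$, we have $\E\log M_{T/2}\le CT^{1/3}\lambda$. Restricting both integrals in $M_T$ to $[0,1]$ and using \eqref{cons} and \eqref{low}, we have $\E\log M_T\ge-CT^{1/3}$. Therefore
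\begin{equation}\label{budget}
\int_{T/2}^T\E P_s\,ds\le CT^{1/3}\lambda .
\end{equation}

\emph{Step 2: localization.} Fix $s$, and let $\mathcal E$ be the event on which $U_s\le T$, $\Theta_{s,2T}(0)\le\lambda$ and
\[
|B(x)|\le T^{1/3}\lambda\,(1+T^{-2/3}|x|)^{2/3}\qquad\text{for all }x .
\]
Then $\PP(\mathcal E^c)\le CT^{-6}$. On $\mathcal E$, for $|z|\le R$, \eqref{glob} gives
\[
Y_s(z)\ge e^{-CT^{1/3}\lambda^{5/3}},\qquad Y_s(z)-\tilde Y_s(z)+\int_{|y|>3R}\bu(s)\tilde Y_s\,dy\le e^{-cT^{1/3}\lambda^2}.
\]
The first bound comes from $x\in[z,z+1]$. In the second the Gaussian factor dominates, because the two spatial arguments of $Z$ are at least $R$ apart. Hence on $\mathcal E$,
\[
P_s\ge\frac12\int_{-R}^R\frac{\bu(s,z)^3}{1+\int_{|y-z|\le4R}\bu(s,y)\,Y_s(y)/Y_s(z)\,dy}\,dz .
\]
By (Z4) and time reversal, $\log Y_s$ has Brownian increments, and it is independent of $\bu(s)$. The integrand is at most $\bu(s,z)^3$, so removing $\mathcal E$ costs at most $CRT^{-3}$ in expectation. By stationarity in space,
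\begin{equation}\label{palm}
\E P_s\ge R\,\E\big[\bu(s,0)^3\,\Psi(\bu(s))\big]-CT^{-2},\qquad\Psi(f)=\E\Big[\Big(1+\int_{-4R}^{4R}fe^{B}dy\Big)^{-1}\Big],
\end{equation}
where the expectation in $\Psi$ is over $B$ only.

\emph{Step 3: the gain from the holes.} Take $\Lambda,K$ from Lemma \ref{holes} and $\gamma$ from Lemma \ref{bm}, and put
\[
\eta=\frac{\log(1+\gamma)}{48\log\Lambda}.
\]
By \eqref{mom}, $\bu(s,\cdot)\le T^{\eta/2}$ on $[-4R,4R]$ with probability at least $1-CT^{-4}$. On this event and the event of Lemma \ref{holes}, we have $\bu(s)\le T^{\eta/2}e^{-\varphi}$ on $[0,4R]$. Here $\varphi$ is as in Lemma \ref{bm} with $L=4R$, the $l_i$ are the lengths $\ell_i\in[T^{1/6},T^{1/3}]$ of the surviving holes, and $(1+\gamma)^m\ge T^{2\eta}$.

We apply Lemma \ref{bm} on the right half-line, and with $m=0$ on the left one. This gives
\[
\Psi(\bu(s))\ge c\,T^{3\eta/2}\lambda^{-2}R^{-1}
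\]
outside an event of probability $CT^{-4}$. By the Cauchy--Schwarz inequality, that event contributes at most $CT^{-2}$ to $\E\bu(s,0)^3$. Now \eqref{budget} and \eqref{palm} yield
\[
\E\bu(T,0)^3\le CT^{-2}+C\lambda^3T^{-2/3-3\eta/2}\le CT^{-2/3-\eta}.
\]

\emph{Step 4: the second moment.} Taking expectations in \eqref{duh} gives $\frac d{dt}\E\bu=\nu\E\bu-\E\bu^3$, and the left hand side is not positive. Integrating over $[T,T+1]$, we get $\E\bu(T+1,0)\le24\,\E\bu(T,0)^3$. The claim follows from $(\E\bu^2)^2\le\E\bu\;\E\bu^3$.
\end{proof}

\begin{lemma}\label{lower}
If $\delta\ge0$ and $T=\min\{t,T_\delta\}$ is large, then $\E\bu(t,0)^2\ge cT^{-4/3}/\log T$.
\end{lemma}

\begin{proof}
Put $t_1=t+1$, $t_2=t_1+T$ and $t_3=t_2+T$. For $s\in[t_1,t_2]$ let $M_s=Z_{s,t_3}\bu(s)(0)$, and let $\mathsf m_s$ be the probability measure with density $M_s^{-1}Z(s,y;t_3,0)\bu(s,y)$. By \eqref{bal} and \eqref{cons},
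\begin{align*}
\int_{t_1}^{t_2}\!\!\int\bu(s)^2\,d\mathsf m_s\,ds\ \ge\ \log\frac{M_{t_1}}{M_{t_2}}\ \ge\ &\bar H(t_1,0)+\min_{x,y\in[0,1]}\log Z(t_1,y;t_2,x)\\
&-2T^{1/3}\big(\Theta_{t_2,t_3}(0)+C\big)-\log U_{t_2}.
\end{align*}
The first three terms on the right are independent. The first and the third are at least $-CT^{1/3}$ with probability $1/2$ each. The second, divided by $T^{1/3}$, converges in law to $\cL(0,0;1,0)$, which is unbounded above. Finally $U_{t_2}\le T$ with probability tending to $1$. Since the left hand side is nonnegative,
\begin{equation}\label{loss}
\int_{t_1}^{t_2}\E\int\bu(s)^2\,d\mathsf m_s\,ds\ge cT^{1/3}.
\end{equation}

By \eqref{glob} and \eqref{cons}, the density of $\mathsf m_s$ is at most $\exp(T^{1/3}[\Theta'-y^2/(8T^{4/3})])$, where
\[
\Theta'=C\big(1+\Theta_{s,t_3}(0)\big)+T^{-1/3}\big(\log U_s+|\bar H(s,0)|\big).
\]
By Lemma \ref{theta}, \eqref{mom} and \eqref{low}, $\Theta'$ has a uniform exponential tail. The integral $J_s=\int_{|y|>R}(1+|y|)^2d\mathsf m_s$ is always at most $CT^{4/3}(1+\Theta')$, and it is at most $CT^{-2}$ when $16\Theta'\le\lambda^2$. Hence $\E[U_s^2J_s]\le CT^{-2}$.

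By (Z2), for $x\in[0,1]$ we have $\bu(s,x)\le C\Upsilon_{s-1}\int e^{-|y|}\bu(s-1,y)\,dy$, and the two factors are independent. So $\E\sup_{[0,1]}\bu(s)^2\le C\,\E\bu(t,0)^2$, and
\[
\E\int\bu(s)^2d\mathsf m_s\le\E\sup_{|y|\le R}\bu(s,y)^2+\E[U_s^2J_s]\le CR\,\E\bu(t,0)^2+CT^{-2}.
\]
Together with \eqref{loss} this proves the claim.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T2}]
Part (a) follows from Lemma \ref{lower}, from Lemma \ref{upper} applied with $T-1$, and from monotonicity in time.

The upper bound on $-\log\bu$ in (b) is \eqref{low}. For the lower bound it suffices to consider $t=T$. Use the slabs of Section 4.3 with $s=T$, with $n$ fixed, and with $\tau_n=T/8$. By (H1) and independence, some slab digs a hole at $0$ with probability at least $1-(1-p_*)^{n+1}$. The probability that any hole at $0$ is spoiled is at most $Cne^{-\sqrt\Lambda}$. We choose $n$, then $\Lambda$, then $T$ large. By Lemma \ref{keep}, with probability at least $1-\epsilon/2$,
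\[
\log\bu(T,0)\le-d_0=-\tfrac12\Lambda^{-n}T^{1/3}.
\]
The statements on $u^*$ follow by letting $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For (i) it suffices to consider $\bu$. The case $\delta=0$ is contained in Theorem \ref{T2}(a). For $\delta<0$ and $\tau=t-1\ge1$, \eqref{cons} gives
\[
\bu(t,0)\le U_1\exp\big(\delta\tau+\tau^{1/3}(\Theta_{1,t}(0)+C)\big).
\]
By Lemma \ref{theta}, the exponent is at most $\delta\tau/2$ outside an event of probability $C\exp(-c|\delta|^{3/2}\tau)$. On that event we use the Cauchy--Schwarz inequality and \eqref{mom}.

For (ii), \eqref{low} shows that $u^*$ is strictly positive. Lemma \ref{sync} applies both to $u$ and to $u^*$, so $u(t,x)/u^*(t,x)\to1$ in probability. The description of the invariant measures follows by taking $u(0)$ distributed according to such a measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
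Fix $t$, a compact interval $I$, and a large $n$. Write $Z^{(k)}$ for $Z^\delta$ between the times $\eps^{-3}t_{k-1}$ and $\eps^{-3}t_k$, and let $J=[-n\eps^{-2},n\eps^{-2}]$. Define $w_0^\pm=u(0)$ and
\[
w_k^+=\min\big\{\eps^{-1}(1+|\cdot|),\,Z^{(k)}w^+_{k-1}\big\},\qquad w_k^-=\min\big\{1,\,\tfrac12Z^{(k)}[1_Jw^-_{k-1}]\big\}.
\]
By \eqref{mom}, $u(\eps^{-3}t_k)\le w_k^+$ for all $k$, with probability tending to $1$ as $\eps\to0$.

For a lower bound let $\kappa=n^{-1/6}$. Each time step has length $\tau=\eps^{-3}t/n$, and $J$ is covered by $Cn^{5/3}$ intervals of length $\tau^{2/3}$. By Lemma \ref{ott}, with probability at least $1-Cn^{8/3}\exp(-cn^{1/6})$ the quantities $N$ of all these intervals, in all $n$ steps, are at most $e^{\kappa/(2\eps)}$. We have $|\mu|t/n\le\kappa/4$ for large $n$. So for small $\eps$, \eqref{small} applies in each step to every $g\le e^{-\kappa/\eps}1_J$. By induction,
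\[
u(\eps^{-3}t_k)\ge e^{-\kappa/\eps}w_k^-\qquad\text{for all }k .
\]

By \eqref{lap}, the functions $g^\pm_{n,\eps}=\eps\log w_n^\pm(\eps^{-2}\cdot)$ converge jointly in law to $h^n_n$ and $\tilde h^n_n$. Here $\tilde h^n$ is defined by \eqref{scheme} with all suprema restricted to $|y|\le n$. We claim that $h^n_n=\tilde h^n_n$ on $I$ with probability tending to $1$ as $n\to\infty$. Unfolding \eqref{scheme},
\[
h^n_n(x)=\sup_{x_0,\dots,x_{n-1}}\ \min_{0\le j\le n}\Big\{h_0(x_0)1_{j=0}+\sum_{k=j+1}^n\Big(\cL(t_{k-1},x_{k-1};t_k,x_k)+\frac{\mu t}n\Big)\Big\},\qquad x_n=x .
\]
The bound \eqref{glob} and Lemma \ref{theta} pass to $\cL$. With probability tending to $1$, the variables $\Theta$ of all $n$ steps are at most $n^{1/3}$. Then, for $x\in I$, the constant sequence has value at least $-Cn$. A sequence with $\max_k|x_k|=r>n$ has value at most $-cr^2+Cn\log r$, as the term $j=0$ shows. This proves the claim.

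Combining the two bounds, we obtain
\[
\lim_{n\to\infty}\ \limsup_{\eps\to0}\ \PP\Big(\sup_I|h_\eps(t,\cdot)-g^+_{n,\eps}|>2n^{-1/6}\Big)=0 .
\]
We apply this to two values $n,n'$ and use the joint convergence of $(g^+_{n,\eps},g^+_{n',\eps})$. It follows that $h^n_n$ is a Cauchy sequence in probability in $C(I)$. The same display then shows that $h_\eps(t,\cdot)$ converges in law to its limit. All these convergences hold jointly with that of $\cL_\eps$, and hence jointly for finitely many times.
\end{proof}

\section{Example -- the Ginzburg--Landau equation with weak noise}

Consider on the real line
\begin{equation}\label{ex}
dv=\big[\partial_x^2v+\nu v-v^3\big]dt+\sigma v\,dW,\qquad\sigma>0 .
\end{equation}
The function $u(t,x)=\sqrt2\,\sigma^{-2}\,v(2\sigma^{-4}t,2\sigma^{-2}x)$ solves \eqref{spde} with parameter $2\nu\sigma^{-4}$. By Theorem \ref{T1}, equation \eqref{ex} bifurcates exactly at
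\[
\nu_c=\frac{\sigma^4}{48},
\]
for every noise strength.

We compare this with the amplitude equation \eqref{sde} for an interval. With $\delta=\nu-\nu_c>0$, its positive stationary state has a density proportional to $\gamma^{2\delta/\sigma^2-1}e^{-\gamma^2/\sigma^2}$, from which the first column below is read off. The second column follows from Theorems \ref{T1} and \ref{T2}, for fixed $\sigma$ and $\delta\downarrow0$.
\[
\begin{array}{l|c|c}
&\text{amplitude equation \eqref{sde}}&\text{equation \eqref{ex} on }\R\\\hline
\text{threshold }\nu_c&\sigma^2/2&\sigma^4/48\\
\text{order of }-\log(\text{amplitude})&\delta^{-1}&\delta^{-1/2}\\
\text{mean square}&\delta&\text{between }c\delta^2/|\log\delta|\text{ and }C\delta^{1+\eta}
\end{array}
\]
Weak It\^o noise thus delays the bifurcation much less on the line than the amplitude equation for an interval suggests. Beyond the threshold, however, the mean square on the line grows more slowly by a power of $\delta$.

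\end{document}
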